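\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\nb}{\nabla}
\newcommand{\ka}{\kappa}

\begin{document}
\title{Sharp Minkowski type inequalities without starshapedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Inverse mean curvature flow bounds integrals of the mean curvature from below by the area, provided the hypersurface is starshaped or outward minimizing. We prove sharp bounds of this kind for all closed immersed submanifolds. Round spheres minimize $\int|H|^p$ among closed hypersurfaces of $\R^{n+1}$ with given area whenever $p\geq p_n$, where $p_3\approx1.42$ and $p_n=1+O(\log n/n)$. The classical range is $p\geq n$. The result holds in every codimension with an exponent less than $2$, and it extends to ambient manifolds of nonnegative sectional curvature. We also prove a sharp conformally invariant Sobolev inequality on submanifolds of any codimension. It yields a sharp Willmore type inequality in warped product manifolds, including hyperbolic and anti-de Sitter--Schwarzschild spaces.
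\end{abstract}
\maketitle

\section{Introduction}
This article concerns the geometric inequalities that come from inverse mean curvature flow. Our aim is to prove sharp versions of them with no assumption on the shape of the hypersurface.

Fix $n\geq2$. A submanifold $\Sigma$ is always smooth, immersed and $n$-dimensional. We write $|\Sigma|$ for its area and $H$ for its mean curvature vector, so that $|H|=n$ on the unit sphere $S^n$. Given a closed manifold $(N,\sigma)$ and a positive function $h$ on an interval $I$, the warped product $N\times_hI$ carries the metric $dr^2+h^2(r)\sigma$. A hypersurface is starshaped if it is a graph over $N$.

Gerhardt \cite{Ger} and Urbas \cite{Urb} proved that the inverse mean curvature flow of a starshaped, mean convex hypersurface of $\R^{n+1}$ exists forever and becomes round. Zhou \cite{Zhou} established long time existence in all warped products with $h'>0$ and $h''\geq0$. A main use of such results is the Minkowski inequality
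\begin{equation}\label{eq:mink}
\int_\Sigma|H|\geq n|S^n|^{\frac1n}|\Sigma|^{1-\frac1n}.
\end{equation}
It was proved for starshaped, mean convex hypersurfaces by Guan--Li \cite{GL}, and for outward minimizing ones by Huisken with the weak flow of \cite{HI} (see also \cite{AFM22}). Under the same kinds of hypotheses there are analogues in anti-de Sitter--Schwarzschild spaces \cite{BHW}, in hyperbolic space \cite{Hu} and in manifolds of nonnegative Ricci curvature \cite{BFM}.

It is a well-known question whether \eqref{eq:mink} holds without these hypotheses; see \cite{DHMT,CEK}. For embedded surfaces in $\R^3$ it has just been settled \cite{LL,TMC,MW}. For $n\geq3$ it is open. By H\"older's inequality, \eqref{eq:mink} is the strongest member of the family
\begin{equation}\label{eq:Lp}
\int_\Sigma|H|^p\geq n^p|S^n|^{\frac pn}|\Sigma|^{1-\frac pn},\qquad p\geq1.
\end{equation}
To our knowledge, for general $\Sigma$ of dimension $n\geq3$ this was known only for $p\geq n$, by the Willmore--Chen inequality \cite{Chen}. The limit $p=\infty$ is the smooth case of Almgren's characterization of the sphere \cite{Alm}. For $p<n$ the Michael--Simon inequality \cite{MS} gives \eqref{eq:Lp} with a smaller constant. Even its sharp form, due to Brendle \cite{Bre21}, has the volume $|B^n|$ of the unit ball in place of $|S^n|$, because its extremal is a flat disc. The sharp $L^p$ inequalities of Agostiniani--Fogagnolo--Mazzieri \cite{AFM22} involve a capacity, which does not control the area.

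The paper is arranged in the following way. Section 2 contains the preliminary facts. In section 3 we prove Theorem \ref{thm:main}, which gives \eqref{eq:Lp} for every closed submanifold of codimension $m$ and every $p\geq p(n,m)$. The exponent $p(n,m)$ is explicit and is always less than $2$. For hypersurfaces it has the values
\[
\begin{array}{c|ccccc}
n&3&4&10&100&n\to\infty\\ \hline
p(n,1)&1.423\ldots&1.342\ldots&1.173\ldots&1.027\ldots&1+\frac{\log n}{2n}+O(\frac1n)
\end{array}
\]
So the threshold, which was $n$, now tends to the conjectured value $1$. The theorem also holds in complete manifolds of nonnegative sectional curvature. We do not reach $p=1$ itself. For the total mean curvature we obtain a sharp bound in which the area is replaced by $\int|H|^{1/n}$ (Theorem \ref{thm:total}).

Section 4 treats warped products over the round sphere under the condition $hh''-h'^2+1\geq0$, which also appears in \cite[Theorem 4.1]{Zhou}. Theorem \ref{thm:warped} states that every closed submanifold satisfies
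\[
\int_\Sigma\Big(\frac{|H|^2}{n^2}+\frac{1-h'^2}{h^2}\Big)\geq|S^n|^{\frac2n}|\Sigma|^{1-\frac2n},
\]
with equality for slices. We derive it from a conformally invariant Sobolev inequality in which both constants are sharp (Theorem \ref{thm:sob}). Section 5 comments on the case $p=1$.

No flow is used. We work with the Alexandrov--Bakelman--Pucci method, in the form developed by Cabr\'e \cite{Cab} for domains and by Brendle \cite{Bre21,Bre23} for submanifolds. Brendle bounds the Jacobian on each normal space by its maximum. We integrate over the normal space instead, which loses nothing on a round sphere. We then let the auxiliary elliptic equation depend nonlinearly on $|H|$, in a way adapted to this integral.

\section{Preliminary Facts}
We collect here the tools used in the next two sections.

\subsection{The Gauss equation}
Let $\Sigma$ be a submanifold of $M^{n+m}$. Let $A$ be its vector valued second fundamental form, $\mathring A$ the trace free part of $A$, and $R_\Sigma$ its scalar curvature. The symbols $\nb$ and $\Delta$ refer to $\Sigma$. We put
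\[
\ka=|H|/n .
\]
If $\bar K$ is the average of the sectional curvatures of $M$ over the planes tangent to $\Sigma$, then the Gauss equation gives
\begin{equation}\label{eq:gauss}
R_\Sigma+|\mathring A|^2=n(n-1)(\ka^2+\bar K).
\end{equation}
In $S^{n+m-1}\times_hI$, the plane spanned by orthonormal vectors $e_1,e_2$ has curvature
\[
\frac{1-h'^2}{h^2}-\frac{hh''-h'^2+1}{h^2}\big(\la e_1,\partial_r\ra^2+\la e_2,\partial_r\ra^2\big).
\]
Writing $\partial_r^T$ for the part of $\partial_r$ tangent to $\Sigma$, we get
\begin{equation}\label{eq:Kbar}
\bar K=\frac{1-h'^2}{h^2}-\frac2n\,\frac{hh''-h'^2+1}{h^2}\,|\partial_r^T|^2 .
\end{equation}
We also recall the Willmore--Chen inequality \cite{Chen}: a closed $\Sigma\subset\R^{n+m}$ satisfies $\int_\Sigma\ka^n\geq|S^n|$, with equality only if it is an embedded round sphere.

\subsection{A covering estimate}
Let $M^{n+m}$ be complete and noncompact with nonnegative sectional curvature. Fix $o\in M$. The asymptotic volume ratio of $M$ is
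\[
\theta=\lim_{r\to\infty}\frac{|B_r(o)|}{|B^{n+m}|r^{n+m}}.
\]
It equals $1$ for Euclidean space, and it is the same for $M$ and $M\times\R$. The next estimate is Brendle's argument \cite{Bre21,Bre23}, written for an arbitrary function and an arbitrary radial weight.

\begin{pro}\label{pro:abp}
Let $\Sigma\subset M$ be closed, let $u\in C^2(\Sigma)$, and let $\rho\geq0$ be lower semicontinuous on $[0,\infty)$. Then
\begin{equation}\label{eq:abp}
\theta\int_{\R^{n+m}}\rho(|\xi|)\,d\xi\leq\int_\Sigma\int_{T_x^\perp\Sigma}\rho(|\nb u+y|)\Big(\frac{\Delta u-\la H,y\ra}{n}\Big)_+^n\,dy\,dx .
\end{equation}
Suppose that $M=\R^{n+m}$, that $\rho>0$, and that both sides are finite and equal. Then $\nb^2u-\la A,y\ra$ is a multiple of the metric whenever its trace is positive.
\end{pro}

\begin{proof}
For $(x,y)\in T^\perp\Sigma$ put $\xi=\nb u(x)+y$, $B=\nb^2u-\la A,y\ra$ and $a=\operatorname{tr}B/n$.

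First let $M=\R^{n+m}$. Minimizing $u(x)-\la\xi_0,x\ra$ over $\Sigma$ shows that every $\xi_0\in\R^{n+m}$ is a value of the map $(x,y)\mapsto\xi$ on the set $\{B\geq0\}$. The Jacobian of this map is $\det B$, and $\det B\leq a^n$ on that set. The area formula gives \eqref{eq:abp}. In the case of equality, $B\geq0$ and $\det B=a^n$ almost everywhere on the open set $\{a>0\}$. Hence $B=aI$ on all of this set.

In general we may assume, by monotone convergence, that $\rho$ is continuous with compact support. Put $\Phi_t(x,y)=\exp_x(t\xi)$. Let $C_r$ be the set of $(x,y)$ for which the geodesic $\gamma(t)=\Phi_t(x,y)$ minimizes $u(c(0))+\frac12\int_0^r|c'|^2$ among curves $c$ from $\Sigma$ to $\gamma(r)$. Every endpoint admits a minimizer, so $\Phi_r(C_r)=M$ by the first variation formula.

Fix $(x,y)\in C_r$. Choose a parallel orthonormal frame along $\gamma$ whose first $n$ vectors span $T_x\Sigma$ at $t=0$. Let $\mathcal R(t)\geq0$ be the matrix of the Jacobi operator. The second variation formula gives
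\begin{equation}\label{eq:index}
B(Z(0),Z(0))+\int_0^r\big(|Z'|^2-\la\mathcal RZ,Z\ra\big)\geq0
\end{equation}
whenever $Z(0)\in T_x\Sigma$ and $Z(r)=0$. Taking $Z=(r-t)e$ with $e$ parallel, we find $I+rB\geq0$. We have $|\det D\Phi_t|=|\det P(t)|$, where
\[
P''=-\mathcal RP,\qquad P(0)=\operatorname{diag}(I_n,0),\qquad P'(0)=\operatorname{diag}(B,I_m).
\]
The matrix $P(t_0)$ is invertible for $0<t_0<r$. Otherwise some nonzero Jacobi field $P(t)v$ vanishes at $t_0$. Extended by zero, it gives equality in \eqref{eq:index}. It is then a minimizer of the index form and must be smooth, which is impossible.

Thus $Q=P'P^{-1}$ is defined on $(0,r)$. It is symmetric, it satisfies $Q'+Q^2\leq0$, and $Q=\operatorname{diag}(B,t^{-1}I_m)+O(t)$ as $t\to0$. The traces $q_1,q_2$ of its diagonal blocks satisfy $q_1'+q_1^2/n\leq0$ and $q_2'+q_2^2/m\leq0$. Therefore $q_1\leq na/(1+ta)$ and $q_2\leq m/t$. Since $(\log\det P)'=q_1+q_2$, we obtain
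\[
|\det D\Phi_r|\leq r^m(1+ra)_+^n\quad\text{on }C_r .
\]
On $C_r$ we have $r|\xi|=d(x,\Phi_r)$, which differs from $d(o,\Phi_r)$ by at most $\delta=\max_\Sigma d(o,\cdot)$. Put $\rho_r(s)=\sup\{\rho(s'):|s'-s|\leq\delta/r\}$. By the area formula,
\[
r^{-n-m}\int_M\rho\big(d(o,\cdot)/r\big)\leq\int_{T^\perp\Sigma}\rho_r(|\xi|)\,(r^{-1}+a)_+^n .
\]
Letting $r\to\infty$ proves \eqref{eq:abp}.
\end{proof}

\subsection{The exponent}
For $m\geq2$ let $Y$ be the first coordinate of a uniformly distributed point of $S^{m-1}$. Its density is proportional to $(1-y^2)^{(m-3)/2}$. Put
\[
\mu_j=\E\,Y_+^j=\frac{\Gamma(\frac m2)\Gamma(\frac{j+1}2)}{2\sqrt\pi\,\Gamma(\frac{m+j}2)},\qquad
p(n,m)=\frac{\mu_n^{1-1/n}}{\mu_{n-1}},
\]
and set $p(n,1)=p(n,2)$. For $m=2$ one has $\mu_j=|B^j|/|S^j|$. For fixed $m\geq2$, Stirling's formula gives $p(n,m)=1+\frac{(m-1)\log n}{2n}+O(\frac1n)$.

\begin{lem}\label{lm:exp}
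We have $1<p(n,m)<2$ for all $n\geq2$ and all $m$.
\end{lem}

\begin{proof}
The lower bound is H\"older's inequality. Let $G$ be a standard Gaussian vector in $\R^m$ and put $\gamma_j=\E(G_1)_+^j=\mu_j\E|G|^j$. H\"older's inequality for $|G|$ gives $p(n,m)\leq\gamma_n^{1-1/n}/\gamma_{n-1}$. Since $\gamma_n^2<\gamma_{n+1}\gamma_{n-1}=n\gamma_{n-1}^2$, it suffices to show that $\gamma_n\geq(n/4)^{n/2}$. This holds for $\gamma_2=1/2$ and $\gamma_3=\sqrt{2/\pi}$. When $n$ increases by $2$, the left side is multiplied by $n+1$ and the right side by at most $e(n+2)/4\leq n+1$.
\end{proof}

\section{The Minkowski inequality with exponent close to one}
The main result of this paper is the following.

\begin{theorem}\label{thm:main}
Let $M^{n+m}$ be a complete noncompact manifold with nonnegative sectional curvature and asymptotic volume ratio $\theta$. Let $\Sigma\subset M$ be a closed immersed submanifold of dimension $n\geq2$. Then for every $p\geq p(n,m)$,
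\begin{equation}\label{eq:main}
\int_\Sigma|H|^p\geq n^p\big(\theta|S^n|\big)^{\frac pn}|\Sigma|^{1-\frac pn}.
\end{equation}
If $M=\R^{n+m}$, equality holds if and only if $\Sigma$ is a round sphere.
\end{theorem}

\begin{Rem}
The submanifold need not be embedded, connected or orientable, and a hypersurface need not be mean convex. For boundaries in manifolds of nonnegative Ricci curvature, \eqref{eq:main} is known for $p\geq n$ \cite{AFM20}, and for $p\geq1$ if the boundary is outward minimizing \cite{BFM}.
\end{Rem}

\begin{Rem}
The constant is sharp for every $\theta\in(0,1]$. Indeed, take $S^n\times_h\R^+$, closed smoothly at $r=0$, with $h''\leq0$ and $h'=\theta^{1/n}$ for large $r$. Then the large slices give equality.
\end{Rem}

Replacing $M$ by $M\times\R$ if necessary, we assume in this section that $m\geq2$.

\subsection{Integration over the normal space}
For $a\in\R$ and $\ka\geq0$ define
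\[
F(a,\ka)=\E\,(a+\ka Y)_+^n .
\]

\begin{pro}\label{pro:F}
Let $M$ and $\Sigma$ be as in Theorem \ref{thm:main}, with $\Sigma$ connected. If $a$ is a H\"older continuous function on $\Sigma$ with $\int_\Sigma a=0$, then
\[
\theta|S^n|\,\mu_n\leq\int_\Sigma F(a,\ka).
\]
\end{pro}

\begin{proof}
Choose $u\in C^2(\Sigma)$ with $\Delta u=na$. We apply Proposition \ref{pro:abp} to the indicator function $\rho$ of $(s,1)$, where $0<s<1$. The function $t\mapsto\E(a+t\ka Y)_+^n$ is convex and even, so $F(a,t\ka)\leq F(a,\ka)$ for $0\leq t\leq1$. Let $J=\{t>0:s^2<|\nb u|^2+t^2<1\}$. In polar coordinates the inner integral in \eqref{eq:abp} is
\[
|S^{m-1}|\int_JF(a,t\ka)\,t^{m-1}dt\leq|S^{m-1}|F(a,\ka)\int_Jt\,dt\leq|S^{m-1}|F(a,\ka)\frac{1-s^2}2 .
\]
The left side of \eqref{eq:abp} is $\theta|S^{n+m-1}|(1-s^{n+m})/(n+m)$. Divide by $1-s$, let $s\to1$, and use the identity $|S^{n+m-1}|=|S^n||S^{m-1}|\mu_n$.
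\end{proof}

\subsection{An inequality in one variable}
The next lemma tells us how to choose $a$.

\begin{lem}\label{lm:key}
Let $p=p(n,m)$ and $b=\mu_n^{1/n}$. Then
\[
F\big(b(1-\ka^p),\ka\big)\leq\mu_n\qquad\text{for all }\ka\geq0,
\]
with equality only for $\ka=0$ and $\ka=1$.
\end{lem}

\begin{proof}
Put $k=p-1\in(0,1)$, $c=bp=\mu_n/\mu_{n-1}$, $a(\ka)=b(1-\ka^p)$ and $\phi(\ka)=F(a(\ka),\ka)$. Then $\phi(0)=\phi(1)=\mu_n$. We show that $\phi$ first decreases, then increases until $\ka=1$, and then decreases.

\emph{Step 1. The sign of $\phi'$.} The variable $\tau=-a(\ka)/\ka=b(\ka^k-\ka^{-1})$ increases from $-\infty$ to $\infty$, and $\phi=0$ when $\tau\geq1$. For $\tau<1$ define
\[
I_j(\tau)=\E(Y-\tau)_+^j,\qquad T(\tau)=\frac{\E[Y(Y-\tau)_+^{n-1}]}{I_{n-1}}=\tau+\frac{I_n}{I_{n-1}},
\]
where $I_0$ is the probability that $Y>\tau$. Since $I_j'=-jI_{j-1}$, the function $T$ is $C^1$ on $(-\infty,1)$. We regard $S=-da/d\ka=c\ka^k$ as a function of $\tau$ and put $D=T-S$. Then
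\[
\frac{d\phi}{d\ka}=n\ka^{n-1}I_{n-1}(\tau)\,D(\tau).
\]
We record three properties of $D$.
\begin{enumerate}
\item[(a)] $D(0)=0$. Indeed $\tau=0$ means $\ka=1$, and $T(0)=c$.
\item[(b)] $D<0$ near $-\infty$. Indeed $T=\E[Y(a+\ka Y)^{n-1}]/\E(a+\ka Y)^{n-1}=O(\ka)$ as $\ka\to0$, while $k<1$.
\item[(c)] $D<0$ near $1$. Indeed $T\leq1$, while at $\tau=1$ the concavity of $a$ gives $S\geq(b-a)/\ka=1+b/\ka$.
\end{enumerate}

\emph{Step 2. A differential equation for $D$.} From now on a prime denotes $d/d\tau$. Integration by parts gives $\E[(1-Y^2)\,d\psi/dY]=(m-1)\E[Y\psi]$ for Lipschitz functions $\psi(Y)$. With $\psi=(Y-\tau)_+^{n-1}$ this reads
\[
(n-1)\big[(1-\tau^2)I_{n-2}-2\tau I_{n-1}-I_n\big]=(m-1)TI_{n-1}.
\]
We also have $T'=(n-1)(I_nI_{n-2}/I_{n-1}^2-1)$. Eliminating $I_{n-2}$, we obtain the Riccati equation
\[
(\tau^2-1)T'=(n-1)(1-T^2)-(m-1)T(T-\tau).
\]
Let $\Pi$ be the amount by which $S$ fails to solve it:
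\[
\Pi=(n-1)(1-S^2)-(m-1)S(S-\tau)-(\tau^2-1)S'.
\]
With the continuous function $\beta=(n+m-2)(T+S)-(m-1)\tau$ we have
\begin{equation}\label{eq:D}
(\tau^2-1)D'+\beta D=\Pi .
\end{equation}
So on each of $(-\infty,-1)$ and $(-1,1)$ there is an integrating factor $\omega>0$ with
\begin{equation}\label{eq:omega}
(\omega D)'=\frac{\omega\,\Pi}{\tau^2-1}.
\end{equation}

\emph{Step 3. The sign of $\Pi$.} Put $s=(S-\tau)/S=(k+\ka^{-p})/p$. This is a positive, strictly decreasing function of $\tau$. From $d\tau/d\ka=(S-\tau)/\ka$ and $dS/d\ka=kS/\ka$ we get $S'=k/s$. Substituting this and $\tau=S(1-s)$ gives
\[
\Pi=(1-S^2)\Big(n-1+\frac ks\Big)-S^2\big((m-1+k)s-2k\big).
\]
Since $S^{-2}=c^{-2}(ps-k)^{2k/p}$, the function $\Pi$ has the same sign as
\[
\Psi(s)=c^{-2}(ps-k)^{2k/p}-1-\frac{(m-1+k)s^2-2ks}{(n-1)s+k}.
\]
The first term is strictly concave, because $0<2k/p<1$ by Lemma \ref{lm:exp}. The numerator of the fraction is positive at $s=-k/(n-1)$. Hence the fraction is an affine function plus a positive multiple of $1/((n-1)s+k)$, and it is convex for $s>0$. Thus $\Psi$ is strictly concave. It follows that
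\begin{equation}\label{eq:star}
\tau_1<\tau_2<\tau_3,\quad\Pi(\tau_1)\geq0,\quad\Pi(\tau_3)\geq0\quad\Longrightarrow\quad\Pi(\tau_2)>0 .
\end{equation}

\emph{Step 4. Conclusion.} By (b) and $\phi(0)=\phi(1)$, the function $D$ is positive somewhere in $(-\infty,0)$. Let $(l,r)$ be any component of $\{\tau<0:D(\tau)>0\}$. By (a) and (b), $l$ is finite and $D(l)=D(r)=0$.

Suppose that $r\leq-1$. Since $\omega D$ rises from $0$ to the right of $l$, equation \eqref{eq:omega} shows that $\Pi>0$ at some point of $(l,r)$. By \eqref{eq:D}, $\Pi(r)=(r^2-1)D'(r)\leq0$. Then \eqref{eq:star} forces $\Pi<0$ on $(r,1)$. So $\omega D$ is increasing on $(-1,1)$, which contradicts (a) and (c).

Therefore $r>-1$. Since $\omega D$ falls to $0$ at $r$, equation \eqref{eq:omega} shows that $\Pi>0$ at some point of $(-1,r)$. Let $r'\geq r$ be the last zero of $D$, which exists by (c). Since $\omega D$ becomes negative after $r'$, we also have $\Pi>0$ at some point of $(r',1)$. By \eqref{eq:star}, $\Pi>0$ on $[r,r']$. Thus $\omega D$ is strictly decreasing there, and so $r=r'$. Now (a) gives $r=0$.

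Hence $(l,0)$ is the only component. We have $D\leq0$ on $(-\infty,l]$, $D>0$ on $(l,0)$ and $D<0$ on $(0,1)$. Together with (b), this proves the lemma.
\end{proof}

\subsection{The proof of Theorem \ref{thm:main}}
We may assume that $\theta>0$. By H\"older's inequality it suffices to treat $p=p(n,m)$, also for the statement on equality. Then $0<1-p/n<1$, so $t\mapsto t^{1-p/n}$ is strictly subadditive and we may assume that $\Sigma$ is connected.

Proposition \ref{pro:F} with $a=0$ shows that $H$ is not identically zero. We scale the metric of $M$ so that $\int_\Sigma\ka^p=|\Sigma|$. Then $a=b(1-\ka^p)$ is Lipschitz and has integral zero. Proposition \ref{pro:F} and Lemma \ref{lm:key} give
\[
\theta|S^n|\mu_n\leq\int_\Sigma F\big(b(1-\ka^p),\ka\big)\leq\mu_n|\Sigma| .
\]
Therefore $\int_\Sigma\ka^p=|\Sigma|\geq(\theta|S^n|)^{p/n}|\Sigma|^{1-p/n}$, which is \eqref{eq:main}.

Suppose that equality holds in $\R^{n+m}$. Then $|\Sigma|=|S^n|$, and $\ka$ takes only the values $0$ and $1$. As $\Sigma$ is connected, $\ka\equiv1$. So equality holds in the Willmore--Chen inequality, and $\Sigma$ is a round sphere. The converse is clear.\qed

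\subsection{Two applications}
A different choice of $a$ bounds the total mean curvature itself.

\begin{theorem}\label{thm:total}
In the setting of Theorem \ref{thm:main}, suppose that the codimension is at most $3$. Then
\[
\Big(\int_\Sigma|H|\Big)^{n+1}\geq n^n\,\theta|S^n|\Big(\int_\Sigma|H|^{\frac1n}\Big)^n .
\]
Equality holds for round spheres in Euclidean space.
\end{theorem}

\begin{proof}
As before we may assume that $\theta>0$, $m=3$ and $\Sigma$ is connected. Then $Y$ is uniform on $[-1,1]$, so $F(a,\ka)\leq\mu_n(a+\ka)_+^{n+1}/\ka$ for $\ka>0$. Take $a=\lambda\ka^{1/n}-\ka$ with $\lambda=\int\ka/\int\ka^{1/n}$. Then $F(a,\ka)\leq\mu_n\lambda^{n+1}\ka^{1/n}$, also where $\ka=0$. Proposition \ref{pro:F} gives $\theta|S^n|\leq\lambda^{n+1}\int\ka^{1/n}$, as claimed.
\end{proof}

Since $p(n,m)<2$, Theorem \ref{thm:main} controls the loss of area under mean curvature flow in every codimension. For related results on hypersurfaces, based on the Minkowski inequality of \cite{AFM22}, see \cite{CDPY}.

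\begin{theorem}
Let $\Sigma_t\subset\R^{n+m}$, $0\leq t<t_*$, be a smooth mean curvature flow of closed submanifolds with $|\Sigma_0|=|S^n|R_0^n$. Then
\[
t_*\leq\frac{R_0^2}{2n},\qquad\int_0^{t_*}\!\!\int_{\Sigma_t}|H|\leq|B^{n+1}|R_0^{n+1}.
\]
Both bounds are attained by the shrinking sphere.
\end{theorem}

\begin{proof}
Write $|\Sigma_t|=|S^n|R(t)^n$. Theorem \ref{thm:main} gives $-\frac d{dt}|\Sigma_t|=\int|H|^2\geq n^2|\Sigma_t|/R^2$. Hence $RR'\leq-n$, and $\int|H|\leq(|\Sigma_t|\int|H|^2)^{1/2}\leq\frac Rn\int|H|^2=-|S^n|R^nR'$. Now integrate in $t$.
\end{proof}

\section{Warped product manifolds when $hh''-h'^2+1\geq0$}
In this section we allow the ambient curvature to be negative.

\begin{theorem}\label{thm:warped}
Suppose that $hh''-h'^2+1\geq0$ on $I$. Then every closed immersed submanifold $\Sigma\subset S^{n+m-1}\times_hI$ of dimension $n\geq2$ satisfies
\begin{equation}\label{eq:warped}
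\int_\Sigma\Big(\frac{|H|^2}{n^2}+\frac{1-h'^2}{h^2}\Big)\geq|S^n|^{\frac2n}|\Sigma|^{1-\frac2n}.
\end{equation}
If $m=1$ and $hh''-h'^2+1>0$, equality holds exactly for the slices. In hyperbolic space $\mathbb H^{n+m}$ the inequality reads
\begin{equation}\label{eq:hyp}
\int_\Sigma\big(|H|^2-n^2\big)\geq n^2|S^n|^{\frac2n}|\Sigma|^{1-\frac2n},
\end{equation}
and equality holds exactly for geodesic spheres of a totally geodesic $\mathbb H^{n+1}$.
\end{theorem}

\begin{Rem}
Hu \cite{Hu} proved \eqref{eq:hyp} for starshaped, mean convex hypersurfaces by inverse mean curvature flow. The strict condition on $h$ holds in Schwarzschild and anti-de Sitter--Schwarzschild spaces of positive mass.
\end{Rem}

For $n\geq3$, Theorem \ref{thm:warped} comes from the case $f=1$ of the following Sobolev inequality.

\begin{theorem}\label{thm:sob}
Let $n\geq3$ and $m\geq1$. Let $M$ be conformal to an open subset of $\R^{n+m}$, and let $\Sigma\subset M$ be an immersed submanifold without boundary. Then for all $f\in C_c^\infty(\Sigma)$,
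\begin{equation}\label{eq:sob}
\int_\Sigma\Big(\frac4{n(n-2)}|\nb f|^2+(\ka^2+\bar K)f^2\Big)\geq|S^n|^{\frac2n}\Big(\int_\Sigma|f|^{\frac{2n}{n-2}}\Big)^{1-\frac2n}.
\end{equation}
If $\Sigma$ is closed and equality holds for some $f>0$, then the image of $\Sigma$ in $\R^{n+m}$ is an embedded round sphere.
\end{theorem}

\begin{Rem}
Neither coefficient on the left can be lowered in $\R^{n+m}$. For the first one, let $f$ concentrate at a point. For the second one, take $f=1$ on a sphere. The weight $\rho$ used below is suggested by the mass transport proof of the Euclidean Sobolev inequality by Cordero-Erausquin--Nazaret--Villani \cite{CNV}.
\end{Rem}

\subsection{An exact integral}
For this weight the integral over the normal space can be computed. We use the Cauchy--Schl\"omilch substitution, as in \cite{BM}. Put $c_n=\int_0^\infty y^n(1+y^2)^{\frac12-n}dy$, which is finite for $n\geq3$.

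\begin{lem}\label{lm:int}
Let $w,z>0$, $\ka\geq0$ and $2a=wz-\ka^2/z$. Then
\[
\int_\R(w+y^2)^{\frac12-n}(a+\ka y)_+^n\,dy=c_n\,\frac{(n-2)wz^n+n\ka^2z^{n-2}}{2(n-1)}.
\]
\end{lem}

\begin{proof}
By continuity we may assume that $\ka>0$. Call the integral $Z$ and put $L=\sqrt{a^2+\ka^2w}=\frac12(wz+\ka^2/z)$. The substitution $t=a+\ka y$ gives
\[
Z=\ka^{2n-2}\int_0^\infty t^{\frac32}\Big(t-2a+\frac{L^2}t\Big)^{\frac12-n}\frac{dt}t .
\]
By the symmetry $t\mapsto L^2/t$ we may replace $t^{3/2}$ by $\frac12(t^{3/2}+L^3t^{-3/2})$. Put $v=t^{1/2}-Lt^{-1/2}$ and $\delta=2(L-a)=2\ka^2/z$. Then
\[
t-2a+\frac{L^2}t=v^2+\delta,\qquad\frac12\big(t^{\frac32}+L^3t^{-\frac32}\big)\frac{dt}t=(v^2+L)\,dv .
\]
Let $c_n'=\int_\R(1+v^2)^{\frac12-n}dv$. Integration by parts gives $\int_\R v^2(1+v^2)^{\frac12-n}dv=c_n'/(2n-4)$. Hence
\[
Z=c_n'\,\ka^{2n-2}\delta^{1-n}\Big(L+\frac\delta{2n-4}\Big)=2^{-n}c_n'\Big(wz^n+\frac n{n-2}\ka^2z^{n-2}\Big).
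\]
For $w=z=\ka=1$ we have $Z=c_n$, and this identifies the constant.
\end{proof}

\subsection{An elliptic equation}
We want the relation in Lemma \ref{lm:int} to hold with $a=\Delta u/n$ and $w=1+|\nb u|^2$. This is an ergodic problem for a viscous Hamilton--Jacobi equation. We solve it by the usual vanishing discount argument (compare \cite{LaLi}).

\begin{lem}\label{lm:pde}
Let $\Sigma\subset\R^{n+m}$ be closed and connected, and let $z_0$ be a smooth positive function on $\Sigma$. There are a constant $\lambda>0$ and a smooth function $u$ such that, with $z=\lambda z_0$,
\begin{equation}\label{eq:pde}
\frac2n\Delta u=(1+|\nb u|^2)z-\frac{\ka^2}z .
\end{equation}
\end{lem}

\begin{proof}
Put $\beta=2/(nz_0)$ and $V=\ka^2/z_0^2$. The function $V$ is smooth, nonnegative and not identically zero. For $\varepsilon\in(0,1]$ and $s\in[0,1]$ consider
\[
\beta\Delta v=\varepsilon v+|\nb v|^2-sV .
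\]
The maximum principle gives $0\leq\varepsilon v\leq\max V$. At a maximum point of $|\nb v|^2$ we have
\[
\beta\la\nb\Delta v,\nb v\ra=\varepsilon|\nb v|^2-s\la\nb V,\nb v\ra-\Delta v\,\la\nb\beta,\nb v\ra .
\]
Bochner's formula then yields $(\Delta v)^2\leq C(1+|\nb v|^2)$ at this point. Since $\beta\Delta v\geq|\nb v|^2-\max V$, we get $|\nb v|\leq C$, with $C$ independent of $\varepsilon$ and $s$. Elliptic estimates now bound all derivatives of $v$ uniformly. The linearized operator is invertible because $\varepsilon>0$. So the continuity method, started from $v=0$ at $s=0$, gives a solution $v_\varepsilon$ for $s=1$.

Fix $x_0\in\Sigma$. Along a sequence $\varepsilon\to0$, the functions $v_\varepsilon-v_\varepsilon(x_0)$ converge smoothly to some $v$, and $\varepsilon v_\varepsilon$ converges to a constant $\lambda^2$ with $\lambda\geq0$. Thus $\beta\Delta v=\lambda^2+|\nb v|^2-V$. If $\lambda=0$, the strong maximum principle makes $v$ constant and $V\equiv0$, which is false. Hence $\lambda>0$, and $u=v/\lambda$ solves \eqref{eq:pde}.
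\end{proof}

\subsection{The proof of Theorem \ref{thm:sob}}
We proceed in three steps.

\subsubsection{The first step}
We make some reductions. By \eqref{eq:gauss}, $n(n-1)$ times the left side of \eqref{eq:sob} is the Yamabe energy of $f$ plus $\int|\mathring A|^2f^2$. So both sides are unchanged when the metric of $M$ is multiplied by $e^{2\varphi}$ and $f$ by $e^{-(n-2)\varphi/2}$. We may therefore take $M=\R^{n+m}$.

If $\Sigma$ is not closed, double a compact domain that contains $\operatorname{supp}f$ in its interior. On the double choose a smooth map $\iota$ into $\R^{n+m}$ that agrees with the given immersion on an open set $O\supset\operatorname{supp}f$. Let $j$ be an embedding of the double in some Euclidean space. Let $\chi\geq0$ be smooth, zero near $\operatorname{supp}f$ and positive outside $O$. Then $(\iota,\chi,\chi j)$ is an immersion, and neither side of \eqref{eq:sob} has changed. Since $m$ is arbitrary, we may assume that $\Sigma$ is closed.

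By the strict subadditivity of $t^{1-2/n}$ we may assume that $\Sigma$ is connected. Approximating $|f|$ by $\sqrt{f^2+\varepsilon}$, we may assume that $f>0$.

\subsubsection{The second step}
Apply Lemma \ref{lm:pde} with $z_0=f^{2/(n-2)}$. After multiplying $f$ by a constant we have $f=z^{(n-2)/2}$. Put
\[
U=\int_\Sigma z^n,\quad W=\int_\Sigma z^n|\nb u|^2,\quad X=\int_\Sigma\ka^2z^{n-2},\quad G=\int_\Sigma z^{n-4}|\nb z|^2 .
\]
The left side of \eqref{eq:sob} is $X+\frac{n-2}nG$, and the right side is $|S^n|^{2/n}U^{1-2/n}$.

We use Proposition \ref{pro:abp} with $\rho(s)=(1+s^2)^{1-n-\frac m2}$. On the left we integrate out $m-1$ coordinates. On the right we integrate out $m-1$ normal directions orthogonal to $H$. The same constant appears on both sides, and we are left with
\[
c_n|S^n|\leq\int_\Sigma\int_\R(1+|\nb u|^2+y^2)^{\frac12-n}\Big(\frac{\Delta u}n+\ka y\Big)_+^n\,dy\,dx .
\]
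By \eqref{eq:pde} and Lemma \ref{lm:int}, this says that
\begin{equation}\label{eq:one}
2(n-1)|S^n|\leq(n-2)(U+W)+nX .
\end{equation}
Multiplying \eqref{eq:pde} by $z^{n-1}$ and integrating by parts, we find
\begin{equation}\label{eq:two}
U+W-X=-\frac{2(n-1)}n\int_\Sigma z^{n-2}\la\nb z,\nb u\ra\leq\frac{n-1}n(G+W).
\end{equation}
We now use \eqref{eq:two}, then \eqref{eq:one}, and then Young's inequality:
\begin{align*}
X+\frac{n-2}nG&\geq X+\frac{n-2}{n-1}(U+W-X)-\frac{n-2}nW\\
&=\frac{(n-2)(U+W)+nX}{n(n-1)}+\frac{n-2}nU\\
&\geq\frac2n|S^n|+\frac{n-2}nU\ \geq\ |S^n|^{\frac2n}U^{1-\frac2n}.
\end{align*}
This proves \eqref{eq:sob}.

\subsubsection{The last step}
Suppose that equality holds. Then it holds in \eqref{eq:one}, hence in Proposition \ref{pro:abp}. Fix $x\in\Sigma$. The open set of normal vectors $y$ with $\Delta u>\la H,y\ra$ is nonempty. This is clear if $H\neq0$, and it follows from \eqref{eq:pde} if $H=0$. On this set $\nb^2u-\la A,y\ra$ is a multiple of the metric. Since it is affine in $y$, we get $\mathring A=0$. So $\Sigma$ is closed, connected and totally umbilic. It therefore covers a round sphere, and the covering is trivial because $n\geq2$.\qed

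\subsection{The proof of Theorem \ref{thm:warped}}
The warped product is conformal to a rotationally symmetric open subset of $\R^{n+m}$, and $\mathbb H^{n+m}$ is conformal to a ball. For $n\geq3$, Theorem \ref{thm:sob} with $f=1$ gives
\[
\int_\Sigma(\ka^2+\bar K)\geq|S^n|^{\frac2n}|\Sigma|^{1-\frac2n},
\]
and equality forces $\Sigma$ to be a totally umbilic embedded sphere. For $n=2$ the left side is conformally invariant by \eqref{eq:gauss}, so the same statement is the Willmore--Chen inequality.

Now \eqref{eq:warped} follows from \eqref{eq:Kbar}, and \eqref{eq:hyp} from $\bar K=-1$. If $hh''-h'^2+1>0$, equality in \eqref{eq:warped} also requires $\partial_r^T=0$, so a hypersurface must be a slice. The closed totally umbilic submanifolds of $\mathbb H^{n+m}$ are the geodesic spheres in the statement. Conversely, slices and geodesic spheres give equality by direct computation.\qed

\section{Some Remarks}
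\begin{enumerate}
\item The case $p=1$ of \eqref{eq:Lp} remains open for $n\geq3$, as does the range $1<p<p(n,m)$. Our exponent is the least one for which the inequality of Lemma \ref{lm:key} holds with some $b$. Indeed, the maximum at $\ka=1$ forces $bp=\mu_n/\mu_{n-1}$, and the value at $\ka=0$ forces $b\leq\mu_n^{1/n}$. We do not claim that it is optimal in Theorem \ref{thm:main}.
\item The case $p=1$ has an additional difficulty: it is false for integral varifolds. The unit disc with multiplicity two has area $2|B^n|$ and first variation of total mass $2n|B^n|$. This violates \eqref{eq:mink}, because $2|B^n|<|S^n|$. Thin convex bodies that converge to this disc do satisfy \eqref{eq:mink}; their total mean curvature tends to the larger value $\pi n|B^n|$.
\item In $\mathbb H^3$ large geodesic spheres do not minimize $\int|H|$ for their area, even among convex surfaces \cite{Nat}. So the minimizing property expressed by \eqref{eq:hyp} does not extend to $p=1$ in general.
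\end{enumerate}

\end{document}
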